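\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{prob}[thm]{Problem}
\numberwithin{equation}{section}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathbb A}
\newcommand{\ep}{\varepsilon}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fc}{\mathfrak c}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\bdy}{\partial}
\newcommand{\G}{\mathsf G}
\DeclareMathOperator{\len}{len}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\diam}{diam}
\newcommand{\step}[1]{\medskip\noindent\textit{#1}}

\title{Existence and uniqueness of the exponential metric of a translation invariant log-correlated planar field for all $\xi>0$}
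\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $h$ be a translation invariant Gaussian field on the plane whose covariance form lies between two constant multiples of that of the Gaussian free field (GFF). We prove that for every $\xi>0$, Liouville first passage percolation for $h$ with parameter $\xi$ converges in probability after rescaling. The limit does not depend on the mollifier, and it is the only metric satisfying a short list of axioms. We assume no isotropy, self-similarity, Markov property, positive correlation or finite range decomposition. For the GFF the limit is the Liouville quantum gravity metric, and the results are due to Gwynne and Miller in the subcritical phase and to Ding and Gwynne in the other phases. Our proofs, including the proof of tightness, use no earlier result on that metric.
\end{abstract}

\tableofcontents

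\section{Introduction}

\subsection{Overview}

Gwynne and Miller \cite{GM}, building on \cite{DDDF,DFGPS,GMlocal}, proved that for $\gamma\in(0,2)$ Liouville first passage percolation (LFPP) for the whole-plane GFF converges to a metric characterized by natural axioms. This is the $\gamma$-Liouville quantum gravity (LQG) metric. Ding and Gwynne \cite{DGtight,DGunique}, using also \cite{Pf}, extended this to every value of the LFPP parameter $\xi>0$, and Devlin \cite{Dev} proved almost sure convergence. For isotropic log-correlated fields in higher dimension, subcritical tightness and properties of subsequential limits are obtained in \cite{DGZ,CZ}.

All of these works concern fields with special structure: rotational symmetry, self-similarity, and a Markov property or a white noise decomposition. The LQG \emph{measure}, by contrast, is one instance of Gaussian multiplicative chaos, which exists for very general fields \cite{Kah,Sha}. Problem 7.19 of \cite{GM} asks whether there is a comparable theory for metrics. We give one in the plane.

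For a Schwartz function $\varphi$ on $\C$ with $\int\varphi=0$, let
\[
\mathcal E(\varphi):=\iint\log\frac1{|x-y|}\,\varphi(x)\varphi(y)\,dx\,dy=\frac1{2\pi}\int\frac{|\hat\varphi(\omega)|^2}{|\omega|^2}\,d\omega .
\]

\begin{defn}
Let $\lambda\ge1$. A centered Gaussian tempered distribution $h$ on $\C$, viewed modulo additive constant, is \emph{$\lambda$-admissible} if its law is translation invariant and
\begin{equation}\label{adm}
\lambda^{-1}\mathcal E(\varphi)\le\Var(h,\varphi)\le\lambda\,\mathcal E(\varphi)\qquad\text{for all such }\varphi .
\end{equation}
Equivalently, $h$ has spectral density $a(\omega)/(2\pi|\omega|^2)$ for an even measurable $a:\C\to[\lambda^{-1},\lambda]$. It is \emph{admissible} if this holds for some $\lambda$.
\end{defn}

The GFF is the case $a\equiv1$. If $a$ depends only on the direction of $\omega$, then $h$ is self-similar but in general anisotropic. Zooming in at a point shows that such a field is not locally a continuous perturbation of a multiple of a linear image of the GFF, unless $1/a$ is the restriction of a quadratic form to the unit circle. A general admissible field is not even asymptotically self-similar. Since distance exponents are not universal among log-correlated fields \cite{DZ}, one should not expect to reduce these metrics to the LQG metric.

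Write $h_r(z)$ for the average of $h$ over $\bdy B_r(z)$, and normalize $h$ by $h_1(0)=0$. Fix $\xi>0$ and a real Schwartz function $\theta$ with $\int\theta=1$. Put $\theta_\ep=\ep^{-2}\theta(\cdot/\ep)$ and $h^*_\ep=h*\theta_\ep$; in \cite{GM}, $\theta$ is a Gaussian density. The \emph{LFPP metric} is
\[
D^\ep_h(z,w):=\inf_{P:z\to w}\int_0^1e^{\xi h^*_\ep(P(t))}|P'(t)|\,dt .
\]
Let $\fa_\ep$ be the smallest median of the $D_h^\ep$-distance between the left and right sides of $[0,1]^2$.

For large $\xi$ the limit is discontinuous even for the GFF. So, as in \cite{DGtight}, we use the \emph{lower semicontinuous (lsc) topology}. In this metrizable topology, $D_n\to D$ means that $\liminf D_n(z_n,w_n)\ge D(z,w)$ whenever $(z_n,w_n)\to(z,w)$, and that for each $(z,w)$ some such sequence has $D_n(z_n,w_n)\to D(z,w)$. Metrics may take the value $\infty$.

\begin{thm}[Convergence of LFPP]\label{thm-conv}
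Let $h$ be admissible and let $\xi>0$. As $\ep\to0$, the metrics $\fa_\ep^{-1}D^\ep_h$ converge in probability in the lsc topology to a metric $D_h$, which is determined by $h$ and does not depend on $\theta$. For fixed $z,w\in\C$ we have $\fa_\ep^{-1}D_h^\ep(z,w)\to D_h(z,w)$ in probability, and $D_h(z,w)<\infty$ a.s. If $f$ is a random bounded continuous function, then $\fa_\ep^{-1}D^\ep_{h+f}$ converges in probability in the lsc topology to the metric $e^{\xi f}\cdot D_h$ of \eqref{weyl}.
\end{thm}

The subcritical phase is described by the two numbers
\[
Q:=\liminf_{\ep\to0}\frac{\log(\fa_\ep/\ep)}{\xi\log\ep^{-1}},\qquad\sigma^2:=\limsup_{\ep\to0}\frac{\Var h_\ep(0)}{\log\ep^{-1}} .
\]

\begin{thm}[The subcritical phase]\label{thm-sub}
We always have $Q>0$ and $Q\ge\xi^{-1}-2\sigma$. If $Q>2\sigma$, then both convergences of metrics in Theorem~\ref{thm-conv} hold in the local uniform topology on $\C\times\C$, and $D_h$ induces the Euclidean topology.
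\end{thm}

For the GFF with $\xi=\gamma/d_\gamma$ and $\gamma\in(0,2)$, one has $\sigma=1$ and $Q=2/\gamma+\gamma/2>2$ by \cite[Theorem 1.5]{DGdim}. So \cite[Theorem 1.1]{GM} is a special case.

\begin{remark}[Translation invariance cannot be dropped]
Let $h^1,h^2$ be independent GFFs, and let $\chi\in C_c^\infty(\C)$ equal $1$ on a disc. Then $h^1+\chi h^2$ satisfies \eqref{adm}. It is $\sqrt2$ times a GFF in the disc, and a GFF far away. For the GFF, $\fa_\ep=\ep^{b(\xi)+o(1)}$ with $b(1/\sqrt6)=1/6$ \cite{DGtight} and $b(\xi)\le2\xi$. Hence $b(\xi)\ne b(\sqrt2\xi)$ for some $\xi$ of the form $2^{-m/2}/\sqrt6$. For this $\xi$, crossing distances in the two regions are different powers of $\ep$, so no normalizing constant works for both.
\end{remark}

\subsection{Axiomatic characterization}

A \emph{path} is a Euclidean-continuous map from a compact interval to $\C$. For a lower semicontinuous metric $D$, we define $\len(P;D)$ as the supremum of $\sum D(P(t_{i-1}),P(t_i))$ over partitions. Lower semicontinuity implies that paths of finite length are $D$-continuous. It also implies that $D$ is bounded below on pairs of points of a compact set at a fixed positive Euclidean distance. For continuous $f$, set
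\begin{equation}\label{weyl}
(e^{\xi f}\cdot D)(z,w):=\inf_{P:z\to w}\int_0^{\len(P;D)}e^{\xi f(P(t))}\,dt ,
\end{equation}
where $P$ has finite length and is parameterized by length. The integral is then the length of $P$ for the new metric.

A \emph{loop} is a Jordan curve. For a round annulus $A$, let $D(\text{across }A)$ be the infimal length of a path joining its two boundary circles. Let $D(\text{around }A)$ be the infimal length of a loop in $A$ separating them.

Let $h$ be admissible. A \emph{$\xi$-metric for $h$} is a lower semicontinuous metric $D_h$, given by a measurable function of $h$ and extended by $D_{h+c}=e^{\xi c}D_h$ for constants $c$, with the following properties.
\begin{enumerate}[I.]
\item \textbf{Length space.} A.s., $D_h(z,w)=\inf_{P:z\to w}\len(P;D_h)$ for all $z,w$.
\item \textbf{Locality.} If $U$ is open and $\bdy B_r(z)\subset U$, then the $e^{-\xi h_r(z)}D_h$-lengths of paths in $U$ are a.s.\ determined by $(h-h_r(z))|_U$.
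\item \textbf{Weyl scaling.} For each $f\in C_c^\infty(\C)$, a.s.\ $D_{h+f}=e^{\xi f}\cdot D_h$.
\item \textbf{Translation invariance.} For each $z$, a.s.\ $D_{h(\cdot+z)}=D_h(\cdot+z,\cdot+z)$.
\item \textbf{Tightness across scales.} There are constants $\fc_r>0$ such that for each round annulus $A$, the following random variables are tight as $r$ ranges over $(0,1]$:
\[
\frac{\fc_re^{\xi h_r(0)}}{D_h(\text{across }rA)}\qquad\text{and}\qquad\frac{D_h(\text{around }rA)}{\fc_re^{\xi h_r(0)}} .
\]
\end{enumerate}
Axiom III makes sense because $f$ lies in the Cameron--Martin space, by \eqref{adm}. The strong and weak LQG metrics of \cite{GM,DGunique} are $\xi$-metrics for the GFF.

\begin{thm}[Existence and uniqueness]\label{thm-unique}
Let $h$ be admissible and let $\xi>0$. The limit in Theorem~\ref{thm-conv} is a $\xi$-metric for $h$. If $D$ and $\wt D$ are $\xi$-metrics for $h$, possibly with different constants $\fc_r$, then there is a deterministic $C>0$ such that a.s.\ $\wt D_h=CD_h$.
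\end{thm}

\begin{cor}[Self-similar fields]\label{cor-scale}
If $a(\omega)$ depends only on $\omega/|\omega|$, then $\fa_\ep$ is regularly varying with exponent $1-\xi Q$, and for each $r>0$, a.s.\ $D_h(r\cdot,r\cdot)=D_{h(r\cdot)+Q\log r}$.
\end{cor}
\begin{proof}
We have $D_h^{r\ep}(r\cdot,r\cdot)=rD^\ep_{h(r\cdot)}$, and $h(r\cdot)$ has the law of $h$ modulo constants. By Theorem~\ref{thm-conv}, $\fa_{r\ep}/\fa_\ep$ has a limit in $(0,\infty)$ for each $r$. So $\fa_\ep$ is regularly varying, and the exponent is $1-\xi Q$ by the definition of $Q$. Now pass to the limit in the first identity.
\end{proof}

\subsection{Outline}

Section~\ref{sec-prelim} collects Gaussian estimates. A Gaussian H\"older inequality takes the place of the Markov property.

\medskip\noindent\textbf{Section~\ref{sec-tight}: tightness.}
Let $\Lambda$ be the worst ratio of the typical distances around and across an annulus, over all admissible fields and all scales. A hole-filling argument, related to an estimate of \cite{DGconf}, shows that geodesics spread their length out after about $\Lambda$ scales. Hypercontractivity \cite{Cha} and the averaging device of \cite{BKS} then bound the variance of log-distances by $O(\log\Lambda)$. So if $\Lambda$ were huge, the shape of one cheap crossing could be reproduced cheaply everywhere. We glue such copies together at low points of the field, and get a loop which is too cheap. No symmetry is needed. Hypercontractivity also replaces positive correlation in the percolation result \cite{MRV}, where lattice symmetry is assumed.

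\medskip\noindent\textbf{Section~\ref{sec-limits}: subsequential limits.}
Bounds on Malliavin derivatives give limits in probability, and we check the axioms for them.

\medskip\noindent\textbf{Section~\ref{sec-unique}: uniqueness.}
As in \cite{GM,DGunique}, we study the optimal bi-Lipschitz constants between two metrics, and use bump functions to force geodesics through shortcuts. The confluence argument of \cite{GM} and the counting argument of \cite{DGunique} are replaced by a first moment bound in the spirit of \cite{vdBK}, tested against cylinder functions of $h$.

\medskip\noindent Section~\ref{sec-end} completes the proofs, and Section~\ref{sec-open} says what remains open.

\section{Preliminaries}\label{sec-prelim}

\subsection{Notation and planar topology}

We write $B_r=B_r(0)$, $\A_{s,t}(z)=B_t(z)\setminus\ol{B_s(z)}$ and $U_r(z)=\A_{r/2,8r}(z)$. For the metric under discussion, put
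\[
X_r(z):=D(\text{across }\A_{r,2r}(z)),\qquad Y_r(z):=D(\text{around }\A_{3r,4r}(z)).
\]
Let $r_j=100^{-j}$, and let $\mathcal Q_j$ be the set of half-open squares of the grid $r_j\mathbb Z^2$. Let $[x]_j$ be the lower left corner of the square of the grid $\frac{r_j}{10}\mathbb Z^2$ containing $x$. Thus $|x-[x]_j|<r_j/4$, and $[x]_n$ determines $[x]_j$ for $j\le n$.

Constants may depend on $\lambda,\xi,\theta$ and on other fixed parameters. In Sections~\ref{sec-prelim} and~\ref{sec-tight} they never depend on $\ep$ or on the choice of the $\lambda$-admissible field. The class of such fields is invariant under $h\mapsto h(r\cdot)$. All $\sigma$-algebras are completed, so events defined by quantifying over paths are measurable.

A \emph{network} is a finite union of paths of finite length. Its \emph{cost} is the sum of their lengths.

\begin{lem}\label{lem-net}
\begin{enumerate}[(a)]
\item Two points of a connected network are joined by a path in it of length at most its cost. A network which separates two points contains a loop which separates them, of length at most its cost.
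\item Suppose the interiors of finitely many loops each meet a continuum $K$ and together cover it. The loops with maximal interiors form a connected set, and their interiors cover $K$. This set meets every continuum which intersects $K$ and has larger diameter than each of the loops.
\item If a continuum $K\subset\C$ is not contained in a line, then $K-K$ has nonempty interior.
\end{enumerate}
\end{lem}
\begin{proof}
(a) A network is a locally connected compact set, so the arc and the loop exist \cite[\S\S50, 61]{Kur}. The length of an arc or a loop equals its one-dimensional Hausdorff measure for the metric, which is at most the cost.

(b) Two Jordan domains with disjoint boundaries are nested or disjoint. So overlapping maximal interiors have intersecting boundaries. A continuum as in the last claim has a point inside one of the maximal loops and a point outside it.

(c) This is known \cite{BJJ}; here is a proof. We may assume $0,u,v\in K$ with $u,v$ linearly independent. For any $x$, the closed connected sets $K+\mathbb Zu$ and $x+K+\mathbb Zv$ stay at bounded Hausdorff distance from two transversal lines, so they intersect. Thus countably many translates of $K-K$ cover $\C$, and Baire's theorem applies.
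\end{proof}

\subsection{Gaussian estimates}

We use the inequalities of Borell--TIS, Dudley, Sudakov, Poincar\'e and Nelson, and the Cameron--Martin theorem; see \cite{Bog}. By \eqref{adm}, variances of linear functionals of $h$ are comparable with those for the GFF.

\begin{lem}\label{lem-osc}
There is $C_0=C_0(\lambda)$ such that for $\nu\in(0,1)$ and $R>0$, the following holds with probability at least $1-C\delta$. For all $x\in B_R$, $|y-x|\le\delta^{1-\nu}$ and $s\in[\delta^{1+\nu},\delta]$,
\[
|h_s(y)-h_\delta(x)|+|h^*_s(y)-h_\delta(x)|\le C_0\sqrt\nu\,\log\delta^{-1}.
\]
\end{lem}
\begin{proof}
Each difference has variance at most $C(\lambda)\nu\log\delta^{-1}+O(1)$. Split the parameters into $O(\delta^{-10})$ cells of side $\delta^{1+\nu}$. By Dudley's bound, the oscillation over a cell has bounded mean. Apply Borell--TIS and a union bound.
\end{proof}

\begin{lem}\label{lem-min}
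There is $c_0=c_0(\lambda)>0$ such that each of the following holds with probability tending to $1$ as $\delta\to0$.
\begin{enumerate}[(a)]
\item For fixed $\eta>0$ and all $x$ in a fixed finite set, $\min_{\ol{B_\eta(x)}}h_\delta=m_\delta+o(\log\delta^{-1})$. Here $m_\delta$ is deterministic and does not depend on $x$.
\item The average of $h_\delta(x+10\delta ie)$ over integers $0\le i\le(1000\delta)^{-1}$ is $o(\log\delta^{-1})$, uniformly over $x\in B_5$ and unit vectors $e$.
\item Given at most $\delta^{-3}$ deterministic segments of length $1/100$ in $B_5$, each of them contains a point where $h_\delta\le-c_0\log\delta^{-1}$.
\end{enumerate}
\end{lem}
\begin{proof}
(a) The minima have the same mean by translation invariance. Their fluctuations are $O(\sqrt{\log\delta^{-1}})$ by Borell--TIS.

(b) Each average has bounded variance. Take a union bound over a $\delta$-net of pairs $(x,e)$, and use Lemma~\ref{lem-osc} with $\nu$ arbitrarily small.

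(c) Cut a segment into $2N$ equal pieces and keep every other one. In each kept piece take a maximal $\sqrt\delta$-separated set. Let $T$ be the average, over the $N$ pieces, of the minimum of $h_\delta$ on this set. Increments between its points have variance at least $\lambda^{-1}\log\delta^{-1}$. So Sudakov's inequality gives $\E T\le-2c_0\log\delta^{-1}$ for small $\delta$, with $c_0$ independent of $N$. Also $T$ is a minimum of centered Gaussians of variance at most $\lambda N^{-1}\log\delta^{-1}+C_N$. For $N$ large, Borell--TIS gives $\mathbb P[T>-c_0\log\delta^{-1}]\le\delta^4$.
\end{proof}

We identify the Cameron--Martin space with the Gaussian Hilbert space of $h$, and write $\|\cdot\|$ for its norm. For a measure $\mu$ on $B_R$ of mass at most $1$, put $I(\mu)=\int h^*_\ep\,d\mu$. In the spectral representation, $I(\mu)$ corresponds to the function $g_\mu(\omega)=\hat\mu(\omega)\hat\theta(-\ep\omega)-\mu(\C)J_0(|\omega|)$, where $J_0$ is the Bessel function. This function is $C_R$-Lipschitz and vanishes at $0$. Inserting a Gaussian weight and using Plancherel's theorem gives $\int_{|\omega|\le100/r_j}|\hat\mu|^2\le Cr_j^{-2}\sum_{S\in\mathcal Q_j}\mu(S)^2$. Hence, for $m\ge0$,
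\begin{align}
\int_{|\omega|\ge1/r_m}\frac{|g_\mu|^2}{|\omega|^2}\,d\omega&\le Cr_m+C\sum_{j\ge m}\Big(1\wedge\frac{r_j}\ep\Big)^2\sum_{S\in\mathcal Q_j}\mu(S)^2,\label{tail}\\
\|I(\mu)\|^2&\le C_R+C\sum_{j\ge0}\Big(1\wedge\frac{r_j}\ep\Big)^2\sum_{S\in\mathcal Q_j}\mu(S)^2 .\label{energy}
\end{align}

\subsection{Local independence}

An event is \emph{local in $U$} if it is determined by $h|_U$ modulo additive constant.

\begin{lem}\label{lem-dec}
Let $U_1,\dots,U_m$ be open sets. Suppose each pair $U_i,U_j$ is separated by a round annulus whose radii have ratio $s_{ij}<1$, and that $\sum_{j\ne i}s_{ij}\le2$ for each $i$. If $E_i$ is local in $U_i$, then $\mathbb P[\bigcap_iE_i]\le\prod_i\mathbb P[E_i]^{1/(4\lambda^2)}$.
\end{lem}
\begin{proof}
Let $\varphi,\psi$ have mean zero, with $\varphi$ supported in $B_s$ and $\psi$ supported outside $B_t$, where $s<t$. The logarithmic potential $u$ of $\psi$ is harmonic in $B_t$, so
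\[
\int_{B_s}|\nabla u|^2\le(s/t)^2\int_{B_t}|\nabla u|^2\le2\pi(s/t)^2\mathcal E(\psi).
\]
Extending $u|_{B_s}$ to $\C$ by reflection doubles its energy. Therefore $|\int\varphi u|\le\sqrt2\,(s/t)\,\mathcal E(\varphi)^{1/2}\mathcal E(\psi)^{1/2}$. For mean zero $\varphi_i\in C^\infty_c(U_i)$, Schur's test and \eqref{adm} now give
\[
\Var\sum_i(h,\varphi_i)\le4\lambda^2\sum_i\Var(h,\varphi_i).
\]
We apply \cite[Theorem 1]{CDP}: if a centered Gaussian vector $(Z_1,\dots,Z_m)$ with blocks $Z_i$ has covariance matrix at most $q$ times its block diagonal part, then $\E\prod f_i(Z_i)\le\prod(\E f_i(Z_i)^q)^{1/q}$ for all $f_i\ge0$. Martingale convergence extends this to infinite blocks.
\end{proof}

\begin{lem}\label{lem-cover}
For $\nu\in(0,1)$ there is $p_0=p_0(\lambda,\nu)>0$ with the following property. Let $J\subset\{1,\dots,n\}$ with $\#J\ge\nu n$. For $j\in J$ and $z\in\C$, let $E_j(z)$ be local in $U_{r_j}(z)$ and have probability at least $1-p_0$. Then with probability at least $1-C_R2^{-n}$, for every $x\in B_R$ the event $E_j([x]_j)$ occurs for at least three quarters of the $j\in J$.
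\end{lem}
\begin{proof}
We have $U_{r_j}([x]_j)\subset\A_{r_j/4,9r_j}(x)$, so Lemma~\ref{lem-dec} applies to these sets. There are at most $C_R10^{4n}$ values of $[x]_n$ and at most $2^n$ subsets of $J$. So the failure probability is at most $C_R10^{4n}2^np_0^{\nu n/(16\lambda^2)}$.
\end{proof}

\section{Tightness across scales}\label{sec-tight}

In this section lengths refer to $D^\ep_h$, with $\ep\le1$. Fix a small $p>0$. For $r\ge\ep$, let $H_r$ be the smallest $p$-quantile of $e^{-\xi h_r(0)}X_r(0)$. Let $V_r$ be the smallest $(1-p)$-quantile of $e^{-\xi h_r(0)}Y_r(0)$. By scaling, $(H_r,V_r)$ is $r$ times the pair $(H_1,V_1)$ for the field $h(r\cdot)$ at mollification scale $\ep/r$. Define
\[
\Lambda=\Lambda_\ep:=2\vee\sup V_1/H_1 ,
\]
where the supremum is over all $\lambda$-admissible fields and all mollification scales in $[\ep,1]$. This is finite, since $\sup_{B_4}|h^*_{\ep'}|$ has bounded mean for $\ep'\in[\ep,1]$. We have $V_r\le\Lambda H_r$ for $r\in[\ep,1]$.

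\begin{thm}\label{thm-tight}
For every sufficiently small $p$, we have $\sup_{\ep\le1}\Lambda_\ep<\infty$.
\end{thm}

\subsection{Good annuli}

Call $(z,r)$ \emph{good} if $X_r(z)\ge\frac14H_re^{\xi h_r(z)}$ and $Y_r(z)<5\Lambda H_re^{\xi h_r(z)}$.

This event is not quite local, because $\theta$ may have unbounded support. Cut $\theta_\ep$ off smoothly inside $B_{\ell_\ep}$, renormalize its integral to $1$, and let $h^\circ_\ep$ be the corresponding mollification of $h$. Since $\theta$ is a Schwartz function, \eqref{adm} and the Sobolev embedding allow us to choose $\ell_\ep=\ep^{1-o(1)}\ge\ep$ so that
\begin{equation}\label{loc}
\E\sup_{B_R(z)}|h^*_\ep-h^\circ_\ep|\le C_R\,\ep\qquad\text{for all }z,R .
\end{equation}

\begin{lem}\label{lem-good}
If $3p\le p_0(\lambda,\nu)$ and $r_n\ge2\ell_\ep$, then the conclusion of Lemma~\ref{lem-cover} holds for the events $E_j(z)=\{(z,r_j)\text{ is good}\}$.
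\end{lem}
\begin{proof}
We may assume $\ep$ is small, since otherwise $n$ is bounded. Consider the same events for $h^\circ_\ep$, with the constants $\frac14,5$ replaced by $\frac12,2$. They are local in $U_{r_j}(z)$, and have probability at least $1-3p$ by \eqref{loc}. Apply Lemma~\ref{lem-cover} to them. Then use \eqref{loc} again, noting that $\ep\le2^{-n}$.
\end{proof}

Let $P\subset B_R$ be a path with $\diam P>\eta$. Let $\mu$ be $\kappa$ times its length measure, where $\kappa>0$ is such that $\mu(\C)\le1$. We call $\mu$ \emph{$\eta$-taut} if for every loop $\Gamma$ with $\diam\Gamma\le\eta$,
\begin{equation}\label{taut}
\mu(\text{interior of }\Gamma)\le\kappa\len\Gamma+\Lambda\diam\Gamma .
\end{equation}
We also count the zero measure as $\eta$-taut.

\begin{lem}[Hole filling]\label{lem-hole}
Let $p$ be small. If $\mu$ is a random $\eta$-taut measure and $r_k\ge\ep$, then $\E\max_{S\in\mathcal Q_k}\mu(S)\le Ce^{-ck/\Lambda}$.
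\end{lem}
\begin{proof}
We may assume $k$ is large. Suppose $(z,r)$ is good, $8r\le\eta$, and $P$ meets $B_r(z)$. Then $P$ crosses $\A_{r,2r}(z)$, so \eqref{taut} gives $\mu(B_{3r}(z))\le20\Lambda\,\mu(B_{3r}(z)\setminus B_r(z))+8\Lambda r$. Therefore
\[
\mu(B_r(z))\le\Big(1-\frac1{20\Lambda}\Big)\mu(B_{3r}(z))+r .
\]
This is also true if $P$ misses $B_r(z)$. So the decreasing sequence $m_j=\mu(B_{r_j/2}(x))$ satisfies $m_j\le(1-\frac1{20\Lambda})m_{j-1}+r_j$ whenever $([x]_j,r_j)$ is good. Apply Lemma~\ref{lem-good} with $n=\lfloor k/2\rfloor$ and $J=(n/2,n]\cap\mathbb Z$. With probability at least $1-C2^{-n}$, we get $m_n\le e^{-cn/\Lambda}+C10^{-n}$ for all $x$.
\end{proof}

\begin{lem}[Coarse graining]\label{lem-coarse}
For each $\zeta\in(0,1/4)$ there is $\nu\in(0,\zeta^2)$ such that the following holds when $p$ is small enough. Let $\delta=r_k\ge\ep^{1-2\nu}$, $n=\lceil(1+\nu)k\rceil$ and $\delta'=r_n$. Let $\ol H$ be a median of the numbers $H_{r_k},\dots,H_{r_n}$. With probability at least $1-C2^{-k}$, for all $x\in B_R$:
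\begin{enumerate}[(a)]
\item some loop in $B_{5\delta}(x)$ surrounds $B_{\delta'}(x)$ and has length at most $\Lambda\delta^{-\zeta}\ol He^{\xi h_\delta(x)}$;
\item every path from $B_{\delta'/2}(x)$ to $\bdy B_{5\delta}(x)$ has length at least $\delta^\zeta\ol He^{\xi h_\delta(x)}$.
\end{enumerate}
\end{lem}
\begin{proof}
Choose $\nu$ with $\xi C_0\sqrt{2\nu}\le\zeta/2$. By Lemma~\ref{lem-good}, for each $x$ three quarters of the pairs $([x]_j,r_j)$ with $k\le j\le n$ are good. So there is a good one with $H_{r_j}\le\ol H$, and a good one with $H_{r_j}\ge\ol H$. Use the first for (a) and the second for (b). Lemma~\ref{lem-osc} lets us replace $h_{r_j}([x]_j)$ by $h_\delta(x)$.
\end{proof}

\subsection{Superconcentration}

Fix $v\in\C$ with $0<|v|\le1/50$, and fix $\eta\in(0,|v|/10)$. For $x\in\C$ and a path $P:[0,1]\to\C$, put
\begin{gather*}
\pi_x(P):=(|P(0)-x|-\eta)_++(|P(1)-x-v|-\eta)_++\max_t\big(|P(t)-x|-\tfrac1{20}\big)_+,\\
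F_x:=\sqrt\Lambda\wedge\inf_P\Big\{\log\Big(1+\frac{\len P}{H_1e^{\xi h_1(x)}}\Big)+\Lambda\pi_x(P)\Big\}.
\end{gather*}
The law of $F_x$ does not depend on $x$.

\begin{lem}\label{lem-var}
If $p$ is small and $\Lambda$ is large enough depending on $v$, then $\Var F_x\le C\log\Lambda$.
\end{lem}
\begin{proof}
\textit{Step 1: the derivative.} If $F_x<\sqrt\Lambda$, then a minimizer $P$ exists by Arzel\`a--Ascoli, and $\pi_x(P)\le\Lambda^{-1/2}$. Let $\mu_x$ be its length measure multiplied by $\kappa=(H_1e^{\xi h_1(x)}+\len P)^{-1}$. Otherwise let $\mu_x=0$. We choose $\mu_0$ measurably and define $\mu_x$ by translating the field.

The variable $F_x$ is bounded and Lipschitz along Cameron--Martin directions, so it has a Malliavin derivative. It is touched from above by the smooth functional of its minimizer, or by a constant. Hence a.s.
\[
\nabla F_x=\xi\int(h^*_\ep-h_1(x))\,d\mu_x .
\]

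We claim that $\mu_x$ is $|v|/2$-taut. Let $\Gamma$ be a loop of diameter at most $|v|/2$ whose interior meets $P$. The endpoints of $P$ are more than $|v|/2$ apart, so at most one lies in the closed interior of $\Gamma$. If neither does, replace the part of $P$ between its first and last visits to $\Gamma$ by an arc of $\Gamma$. If one does, delete the part of $P$ from that endpoint to the farthest visit to $\Gamma$. In both cases $\pi_x$ increases by at most $\diam\Gamma$. Minimality and $\log(1+t)\le t$ give \eqref{taut}. By Lemma~\ref{lem-hole} and \eqref{energy},
\begin{equation}\label{grad}
\E\|\nabla F_x\|^2\le C\Lambda .
\end{equation}

\step{Step 2: averaging.} Let $\bar F$ and $\bar\mu$ be the averages of $F_x$ and $\mu_x$ over $x\in B_{1/\Lambda}$. For such $x$ we have $|F_x-F_0|\le3+\xi|h_1(x)|$. So it suffices to bound $\Var\bar F$. The bound \eqref{grad} holds for $\bar F$ by Jensen's inequality, and $\|\nabla\bar F-\xi I(\bar\mu)\|\le C$. Since $\E\mu_x$ is the translate of $\E\mu_0$ by $x$,
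\[
\E\bar\mu(S)\le1\wedge\Lambda^2r_j^2\qquad\text{for }S\in\mathcal Q_j .
\]

\step{Step 3: hypercontractivity.} Let $T_t$ be the Ornstein--Uhlenbeck semigroup. Nelson's inequality and $0\le\bar\mu(S)\le1$ give
\[
\E[(T_t\bar\mu(S))^2]\le\|\bar\mu(S)\|_{L^{1+e^{-2t}}}^2\le(\E\bar\mu(S))^{1+\tanh t}.
\]
Apply \eqref{energy} to the measure $T_t\bar\mu$ to get
\[
\E\|T_t\nabla\bar F\|^2\le C+C\sum_{j\ge0}(1\wedge\Lambda^2r_j^2)^{\tanh t}\le C\log\Lambda+\frac C{\tanh t}.
\]
The left side is also at most $C\Lambda$, by \eqref{grad}. Insert the smaller of the two bounds into the identity $\Var\bar F=2\int_0^\infty e^{-2t}\,\E\|T_t\nabla\bar F\|^2\,dt$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-tight}}

Let $\zeta=\frac15\min\{1,\xi c_0\}$, with $c_0$ from Lemma~\ref{lem-min}. Take $\nu$ as in Lemma~\ref{lem-coarse}, and $p$ small enough for the lemmas above. Suppose the theorem fails. Since $\Lambda_\ep$ is monotone in $\ep$, there is a sequence of $\lambda$-admissible fields and of scales $\ep\to0$ along which
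\begin{equation}\label{record}
\Lambda\to\infty\qquad\text{and}\qquad V_1\ge\Lambda H_1/2 .
\end{equation}
Below, $\delta=r_k$ is a small constant, and limits are taken along this sequence with $\delta$ fixed.

\step{Step 1: cheap hops.} Let $P$ be a shortest crossing of $\A_{1,2}(0)$, stopped when it first reaches distance $1/100$ from its starting point. The event $\{X_1(0)\le H_1\}$ has probability at least $p$. After passing to a subsequence, the conditional law of the range of $P$ given this event converges, for the Hausdorff topology. The limit is a law $\mathbf Q$ on continua with diameter in $[1/100,1/50]$. Let $K$ be in the support of $\mathbf Q$. We claim that for each $\eta>0$, with probability tending to $1$,
\begin{equation}\label{hop}
\parbox{0.82\textwidth}{for all $x\in B_5$ and $v\in K-K$, there is a path in $B_{1/10}(x)$ from $B_\eta(x)$ to $B_\eta(x+v)$ of length at most $\sqrt\Lambda\,H_1$.}
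\end{equation}

By compactness it suffices to treat one point $x$ and one nonzero $v=y_0-x_0$, with $x_0,y_0\in K$ and $\eta$ arbitrarily small. With probability bounded below, $P$ has length at most $H_1$ and lies within Hausdorff distance $\eta$ of $K$. In that case a subpath of $P$, possibly reversed, has $\pi_{x_0}=0$. So $F_{x_0}\le C$ with probability bounded below. Lemma~\ref{lem-var} then gives $\E F_x=O(\sqrt{\log\Lambda})$. Hence $F_x\le\frac14\log\Lambda$ with probability tending to $1$, which gives the required path with $2\eta$ in place of $\eta$.

\step{Step 2: building a loop.} Let $y_1,\dots,y_N$ be a cyclic sequence which winds once around the origin within distance $1/20$ of $\bdy B_{7/2}$. Suppose each $y_{i+1}-y_i$ is within $\delta'/2$ of $K-K$. By \eqref{hop} there are paths from $B_{\delta'}(y_i)$ to $B_{\delta'}(y_{i+1})$. Add the loops around the $y_i$ from Lemma~\ref{lem-coarse}(a). These paths and loops, together with the interiors of the loops, separate the two boundary circles of $\A_{3,4}(0)$. A crossing of this annulus cannot enter an interior without meeting a loop, so the paths and loops alone also separate. By Lemma~\ref{lem-net}(a),
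\begin{equation}\label{build}
Y_1(0)\le N\sqrt\Lambda\,H_1+\Lambda\delta^{-\zeta}\ol H\sum_{i=1}^Ne^{\xi h_\delta(y_i)} .
\end{equation}
The points $y_i$ may depend on $h$.

\step{Step 3: some $K$ in the support is not a segment.} By Lemma~\ref{lem-net}(c), $K-K$ contains a ball $B_{4\eta}(v)$. Choose points $x_0,x_2,x_4,\dots$ going around $\bdy B_{7/2}$ with spacing at most $\eta$, and put $x_{2i+1}=x_{2i}+v$. Let $y_i$ minimize $h_\delta$ on $\ol{B_\eta(x_i)}$. Since $K-K$ is symmetric, it contains every $y_{i+1}-y_i$. The number $N$ does not depend on $\delta$. So for small $\delta$, \eqref{build} and Lemma~\ref{lem-min}(a) give, far enough along the sequence,
\[
V_1\le N\sqrt\Lambda\,H_1+\Lambda\delta^{-2\zeta}\ol He^{\xi m_\delta}.
\]

On the other hand, $P$ visits the centers of at least $c/\delta$ disjoint balls of radius $5\delta$. Apply Lemma~\ref{lem-coarse}(b) to each. Cover $\ol{B_2}$ by finitely many balls of radius $\eta$ and use Lemma~\ref{lem-min}(a). For small $\delta$ these estimates fail with probability less than $p$, so $H_1\ge\delta^{-1+2\zeta}\ol He^{\xi m_\delta}$. Thus $V_1\le(N\sqrt\Lambda+\delta^{1-4\zeta}\Lambda)H_1$. For small $\delta$ this contradicts \eqref{record}.

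\step{Step 4: every $K$ in the support is a segment.} With probability at least $p-o(1)$, the path $P$ has length at most $H_1$ and is within Hausdorff distance $\delta'/4$ of a segment of length at least $1/100$. Apply Lemma~\ref{lem-coarse}(b) at points spaced $10\delta$ apart on this segment. Jensen's inequality and Lemma~\ref{lem-min}(b) give, for small $\delta$,
\[
H_1\ge\delta^{-1+2\zeta}\ol H .
\]

Now fix one $K$ in the support, with unit direction $e$. Choose $N\le C\delta^{-1-\nu}$ points $x_i$ going around $\bdy B_{7/2}$ with spacing at most $\delta'/2$. By Lemma~\ref{lem-min}(c), there are $t_i\in[0,1/100]$ such that $y_i=x_i+t_ie$ satisfies $h_\delta(y_i)\le-c_0\log\delta^{-1}$. Since $(t_{i+1}-t_i)e\in K-K$, we may apply \eqref{build}. We get
\[
V_1\le N\sqrt\Lambda\,H_1+C\Lambda\delta^{-1-\nu-\zeta+\xi c_0}\ol H\le\big(N\sqrt\Lambda+C\delta^{\zeta}\Lambda\big)H_1 .
\]
For small $\delta$ this again contradicts \eqref{record}. \qed

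\subsection{Consequences}

From now on $p$ is fixed and small, and $\Lambda$ is a constant.

\begin{prop}\label{prop-scales}
\begin{enumerate}[(a)]
\item For each round annulus $A$, the distances across and around $rA$, divided by $H_re^{\xi h_r(0)}$, are tight in $(0,\infty)$, uniformly over $r\ge\ep$ and $h$. The same holds for the distance between two fixed disjoint nondegenerate continua, with $r=1$. In particular $H_1\asymp\fa_\ep$, and changing $p$ changes $H_r$ by a bounded factor.
\item There are $\beta,C>0$ such that $C^{-1}(s/r)^C\le H_s/H_r\le C(s/r)^\beta$ for $\ep\le s\le r$.
\end{enumerate}
\end{prop}
\begin{proof}
By scaling, take $r=1$. The claims are clear when $\ep$ is bounded below.

(a) Every loop around $\A_{3,4}(7/2)$ crosses $\A_{1,2}(0)$. So $X_1(0)\le Y_1(7/2)$, which gives $H_1\le CV_1$. Theorem~\ref{thm-tight} for all $p'\le p$ now shows that $H_1/X_1(0)$ and $Y_1(0)/H_1$ are tight.

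Let $\delta$ be small and fixed. Each distance in the statement is at least the minimum of finitely many variables $X_\delta(z_i)$. By Lemma~\ref{lem-net}, it is at most the sum of finitely many variables $Y_\delta(z_i)$. So it is tight in $(0,\infty)$ after division by $H_\delta$. Applied to $X_1(0)$, this gives $H_1\asymp H_\delta$, uniformly for small $\delta$ in a compact range. This proves (a). With scaling it also gives $H_s\asymp H_r$ for $s/r\in[1/2,1]$, and hence the lower bound in (b).

(b) We use that $-h$ has the same law as $h$. Fix a large $k$ and let $\ep$ be small. With positive probability, all of the following hold:
\begin{itemize}
\item there is a loop around $\A_{3,4}(0)$ of $D_h^\ep$-length at most $CH_1$;
\item there is a loop around $\A_{3,4}(3)$ of $D^\ep_{-h}$-length at most $CH_1$;
\item the conclusion of Lemma~\ref{lem-good} holds for both fields, with $J=\{1,\dots,k\}$ and $R=4$.
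\end{itemize}
The two loops meet at some point $x$. For at least $k/2$ values of $j\in J$, the pair $([x]_j,r_j)$ is good for both fields. Both loops cross the disjoint annuli $\A_{r_j,2r_j}([x]_j)$. Summing over these $j$,
\[
\sum_jH_{r_j}\le\sum_jH_{r_j}\cosh\big(\xi h_{r_j}([x]_j)\big)\le CH_1 ,
\]
where $C$ does not depend on $k$. For $k$ large, some $j\le k$ therefore has $H_{r_j}\le H_1/2$. Rescale and iterate.
\end{proof}

Since $H_\ep\asymp\ep$, part (b) gives $Q\ge\beta/\xi>0$. For the GFF, positivity of $Q$ is due to \cite{DGS}.

Say that $\mathsf L(\eta,\rho)$ holds at $x$ if $\A_{\rho,\eta}(x)$ contains a separating loop of length at most $\eta\,D(\text{across }\A_{\rho,\eta}(x))$. Suppose $Y_{r_j}([x]_j)<AX_{r_j}([x]_j)$ for at least half of the $j\in(k,2k]$. The corresponding annuli are disjoint, so the distances across them sum to at most the distance across $\A_{r_{2k}/2,r_k}(x)$. Therefore
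\begin{equation}\label{smallloop}
\mathsf L(\eta,r_{2k}/2)\text{ holds at $x$ whenever }\eta\ge\max\{r_k,2A/k\}.
\end{equation}

\section{Subsequential limits}\label{sec-limits}

Fix $h$ and a sequence $\ep_n\to0$, and put $D_n=\fa_{\ep_n}^{-1}D_h^{\ep_n}$.

\begin{prop}\label{prop-sub}
Along a subsequence, $D_n$ converges in probability in the lsc topology to a $\xi$-metric $D_h$. Along it, the following also converge in probability:
\begin{itemize}
\item $\fa_{\ep_n}^{-1}D^{\ep_n}_{h+f}\to e^{\xi f}\cdot D_h$, for each random bounded continuous $f$;
\item $D_n(K,K')\to D_h(K,K')$, for disjoint sets $K,K'$ which are finite unions of nondegenerate continua.
\end{itemize}
\end{prop}

By \eqref{smallloop}, Lemma~\ref{lem-good} and Proposition~\ref{prop-scales}, we can choose $\rho_k>0$, $R_k\uparrow\infty$ and $n_k\uparrow\infty$ such that for $n\ge n_k$, with probability at least $1-2^{-k}$,
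\begin{equation}\label{reg}
D_n\text{ satisfies }\mathsf L(1/k,\rho_k)\text{ on }B_k,\qquad\text{and}\qquad D_n(\bdy B_{R_k},\bdy B_{2R_k})\ge k .
\end{equation}
For the second condition we use $H_R\ge cR^\beta H_1$ and $\Var h_R(0)\le\lambda\log R$. Let $k_n$ be the largest $k$ with $n_k\le n$ for which \eqref{reg} fails, or $0$ if there is none. The variables $k_n$ are tight.

\begin{lem}\label{lem-compact}
For disjoint closed discs $K,K'$, the sequence $D_n(K,K')$ is relatively compact for convergence in probability.
\end{lem}
\begin{proof}
By \eqref{reg} and Proposition~\ref{prop-scales}, it suffices to treat $F_n=M\wedge D_n(K,K'\cup\bdy B_R)$ for large fixed $M,R$. We use a compactness argument of the type in \cite{DMN}.

As in Lemma~\ref{lem-var}, $\nabla F_n=\xi MI(\mu)$. Here $\mu$ is $M^{-1}$ times the $D_n$-length measure of a geodesic if $F_n<M$, and $\mu=0$ otherwise. This measure is $\eta$-taut for a small fixed $\eta$. Indeed, a small loop surrounding an endpoint of the geodesic meets the corresponding target set, so we can reroute along the loop.

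By Lemma~\ref{lem-hole} and \eqref{tail}, the part of $\nabla F_n$ with frequencies $|\omega|\ge1/r_m$ has mean square at most $Ce^{-cm}$, uniformly in $n$. The remaining part ranges over a fixed compact set, by Arzel\`a--Ascoli applied to the functions $g_\mu$. So for each $t>0$ there is a finite-dimensional subspace $\mathcal V$ of the Gaussian Hilbert space with $\E\operatorname{dist}(\nabla F_n,\mathcal V)^2\le t$ for all $n$.

The Poincar\'e inequality, conditionally on $\mathcal V$, gives $\E(F_n-\E[F_n|\mathcal V])^2\le t$. The variables $\E[F_n|\mathcal V]$ are bounded in the Gaussian Sobolev space over $\mathcal V$, so they are relatively compact in $L^2$. Hence so is $(F_n)$.
\end{proof}

Pass to a subsequence along which $D_n(K,K')$ converges a.s.\ for all disjoint rational closed discs. The limits lie in $(0,\infty)$ by Proposition~\ref{prop-scales}. For $z\ne w$, let $D(z,w)=D_h(z,w)$ be the supremum of these limits over pairs of discs containing $z$ and $w$ in their interiors. Put $D(z,z)=0$. Then a.s.\ $D_n\to D$ in the lsc topology, and $D$ is symmetric and positive off the diagonal.

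\begin{lem}\label{lem-det}
Fix a realization as above, and a further subsequence along which $k_n$ is bounded. Then $D$ is a length metric. Along this subsequence, $D_n(K,K')\to D(K,K')$ for $K,K'$ as in Proposition~\ref{prop-sub}. Moreover $e^{\xi f_n}\cdot D_n\to e^{\xi f}\cdot D$ whenever the $f_n$ are uniformly bounded continuous functions converging locally uniformly to $f$.
\end{lem}
\begin{proof}
\textit{Gluing.} Consider paths of bounded $D_n$-length, with Euclidean diameter bounded below, and with an endpoint converging to $y$. By \eqref{reg}, they meet loops around $y$ whose lengths and diameters tend to $0$. Two such sequences of paths can therefore be joined at vanishing cost near $y$. This proves the triangle inequality for $D$. The loops also meet any nondegenerate continuum through $y$, so $\limsup D_n(K,K')\le D(K,K')$. The reverse inequality follows from lsc convergence and compactness.

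\step{Compactness.} Let $P_n$ be paths from a bounded set with $D_n$-lengths $L_n\to L<\infty$, parameterized at constant speed on $[0,1]$. They stay in a bounded set by \eqref{reg}. They are equicontinuous, since otherwise $D$ would vanish at a pair of distinct points. So a subsequence converges uniformly to a path $P$ with $D(P(s),P(t))\le L|t-s|$. The $e^{\xi f}$-weighted length of $P$ is at most
\[
L\int_0^1e^{\xi f(P(t))}dt=\lim L_n\int_0^1e^{\xi f_n(P_n(t))}dt .
\]
This shows that $D$ is a length metric. It also gives the lower bound in the definition of lsc convergence for $e^{\xi f_n}\cdot D_n$.

\step{Approximation.} Let $P$ have finite $D$-length, and cut it into pieces of small length. For each piece with distinct endpoints, take $D_n$-geodesics whose endpoints converge to those of the piece and whose lengths converge to the $D$-distance between them. These geodesics have small Euclidean diameter for large $n$, since $D$ is locally bounded below away from the diagonal. Glue them as above. The weighted length of the result is at most a Riemann sum for the weighted length of $P$, plus a small error. A diagonal argument gives the required approximating sequence.
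\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop-sub}]
For each $M$, Lemma~\ref{lem-det} applies along $\{n:k_n\le M\}$ when this set is infinite. Since the $k_n$ are tight, we get the two convergences in probability, taking $f_n=f*\theta_{\ep_n}$. Also $\liminf k_n<\infty$ a.s., which gives Axiom I.

For $f\in C_c^\infty$, the laws of $h+f$ and $h$ modulo constants are equivalent. So $\fa_{\ep_n}^{-1}D_{h+f}^{\ep_n}\to D_{h+f}$, which gives Axiom III. Axiom IV is inherited from LFPP.

For Axiom II, let $B$ be a disc with $\ol B\subset U$, and let $K,K'\subset B$ be disjoint closed discs. By \eqref{loc}, $e^{-\xi h_r(z)}D(K,K'\cup\bdy B)$ is a limit in probability of functions of $(h-h_r(z))|_U$. By lower semicontinuity, these numbers determine $e^{-\xi h_r(z)}(D(x,y)\wedge D(x,\bdy B))$ for $x,y\in B$. Hence they determine the lengths of paths in $B$.

For Axiom V, let $\fc_r$ be any subsequential limit of $H_r/\fa_{\ep_n}$. Let $A'$ be a concentric annulus compactly contained in $A$. Lsc convergence gives $D(\text{across }rA)\ge\limsup D_n(\text{across }rA')$. The compactness argument above, which needs no bound on $k_n$ for paths in a bounded set, and Lemma~\ref{lem-net}(a) give $D(\text{around }rA)\le\liminf D_n(\text{around }rA')$. Now apply Proposition~\ref{prop-scales}.
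\end{proof}

\section{Uniqueness}\label{sec-unique}

Let $D=D_h$ and $\wt D=\wt D_h$ be $\xi$-metrics, with constants $\fc_r$ and $\wt\fc_r$. A tilde on a distance refers to $\wt D$. Put $W_r(z)=\fc_re^{\xi h_r(z)}$.

\subsection{Bi-Lipschitz equivalence}

The following argument adapts those of \cite{GMlocal,DGconst}.

\begin{prop}\label{prop-bilip}
There is a deterministic $C$ such that a.s.\ $C^{-1}D\le\wt D\le CD$.
\end{prop}
\begin{proof}
Let $\kappa_k$ be a median of the ratios $\wt\fc_{r_j}/\fc_{r_j}$ for $j\in(k,2k]$. Apply Lemma~\ref{lem-cover} to those $j$ whose ratio is at most $\kappa_k$. By Axioms II, IV and V and the Borel--Cantelli lemma, there is a constant $A$ such that a.s.\ the following holds for each $R$ and all large $k$. Every point of $B_R$ lies in a ball $B_r(z)$, with $r_{2k}\le r\le r_k$, such that $\wt Y_r(z)<A\kappa_kX_r(z)$.

Let $P$ be a path of finite $D$-length with distinct endpoints, starting at time $t_0=0$. Given $t_{i-1}$, choose such a ball $B_r(z)$ containing $P(t_{i-1})$, and let $t_i$ be the next exit time from $B_{2r}(z)$. Stop when there is no exit. The corresponding loops have total $\wt D$-length at most $A\kappa_k\len(P;D)$. By Lemma~\ref{lem-net}(b), some of them form a connected network passing within $12r_k$ of both endpoints of $P$.

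Lower semicontinuity gives $\wt D\le A(\liminf\kappa_k)D$ wherever $D<\infty$. In the same way, $D\le A(\liminf\kappa_k^{-1})\wt D$ wherever $\wt D<\infty$. Each metric is finite at some pair of distinct points, by Axiom V. So neither $\liminf$ is zero, and therefore both are finite.
\end{proof}

We may thus use the constants $\fc_r$ for both metrics. Multiply $\wt D$ by a constant so that the smallest deterministic constants in the two inequalities
\begin{equation}\label{opt}
\wt D\le C_*D,\qquad D\le C_*\wt D
\end{equation}
are the same number $C_*\ge1$. We assume $C_*>1$ and derive a contradiction.

\subsection{Forcing a geodesic through a shortcut}

Let $K,K'$ be disjoint closed discs lying outside $B_{8r}(z)$, and let $\tau>0$. Let $\mathsf S_r(z)$ be the following event. Every path from $K$ to $K'$ of $D$-length at most $D(K,K')+\tau W_r(z)$ has a subpath $P'\subset B_{8r}(z)$ whose endpoints $u,v$ satisfy
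\[
\wt D(u,v)\le C_*\len(P';D)-\tau W_r(z).
\]
For a function $f$, write $f_{z,r}=f((\cdot-z)/r)$.

\begin{prop}\label{prop-force}
For each $q\in(0,1)$ there exist $A,\tau>0$, a finite set $\mathcal F\subset C_c^\infty(\A_{2,6}(0))$ of nonpositive functions, and a set $\mathcal R\subset(0,1]$ with the following property. For $r\in\mathcal R$ and $z\in\C$, there is an event $E_r(z)$ which is local in $U_r(z)$ and has probability at least $1-q$. On $E_r(z)$, if a $D$-geodesic from $K$ to $K'$ hits $B_r(z)$, then:
\begin{enumerate}[(i)]
\item it spends time at most $AW_r(z)$ in $B_r(z)$;
\item for some $f\in\mathcal F$, the event $\mathsf S_r(z)$ occurs for the field $h+f_{z,r}$.
\end{enumerate}
For $r\in(0,1]\setminus\mathcal R$, the same holds with $D$ and $\wt D$ interchanged.
\end{prop}
\begin{proof}
Let $d=W_r(z)^{-1}D(z+r\cdot,z+r\cdot)$, and define $\wt d$ in the same way. We work in these coordinates. Conditions of the following three kinds hold with probability as close to $1$ as we like, uniformly in $z$ and $r$, once the constants are suitably chosen.
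\begin{itemize}
\item Paths in $\mathcal A:=\ol{B_7}\setminus B_1$ of diameter at least a given number have length bounded below. This follows from Axiom V.
\item Each of finitely many given annuli contains a separating loop of bounded length. This also follows from Axiom V.
\item For a given $\eta<1/2$ and small enough $\rho$, $\mathsf L(\eta,\rho)$ holds on $\ol{\A_{2,6}(0)}$. This follows from \eqref{smallloop} and Lemma~\ref{lem-cover} for the field $h(z+r\cdot)$.
\end{itemize}

\step{Step 1: the event.} We choose constants in the order listed. Each condition is imposed on both $d$ and $\wt d$, and the constants are chosen so that the total failure probability is at most $q/2$.
\begin{enumerate}
\item Choose $N$ with $2^{-N/(4\lambda^2)}\le q/2$, and $N$ distinct points $g\in\bdy B_4$, called \emph{gates}. Choose $\rho_0<1/4$ so small that the discs $B_{2\rho_0}(g)$ satisfy the hypothesis of Lemma~\ref{lem-dec}. The \emph{terminals} of $g$ are the segments $[g-2\rho_0,g-\rho_0/4]$ and $[g+\rho_0/4,g+2\rho_0]$.

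\item Choose $A$ so that there are a loop around $\A_{7,7.5}(0)$ and a path in $U_1(0)$ joining it to $\bdy B_6$, with total length at most $A$. Choose $m_0$ so that paths in $\mathcal A$ of diameter at least $1$ have length at least $m_0$.

\item Let $\eta_1=\min\{1/4,\,m_0/(4A+4)\}$, and choose $\rho_1<\eta_1$ so that $\mathsf L(\eta_1,\rho_1)$ holds.

\item Divide $\bdy B_6$ into closed arcs of length at most $\rho_1/10$. For each ordered pair of disjoint arcs $\alpha_1,\alpha_2$ and each gate $g$, fix disjoint continua $\Pi_1,\Pi_2$ as follows. The set $\Pi_i$ consists of $\alpha_i$, a radial segment from $\alpha_i$ to $\bdy B_5$, the $i$th terminal of $g$, and a simple arc in $\ol{\A_{3,5}(0)}\setminus B_{2\rho_0}(g)$ joining the radial segment to the terminal. Let $\rho_2\le\rho_1/2$ be a lower bound for all the distances $\operatorname{dist}(\Pi_1,\Pi_2)$; thus $\rho_2\le\rho_0/2$. Choose $m_1\le\min\{1,m_0/2\}$ so that paths in $\mathcal A$ of diameter at least $\rho_2$ have length at least $m_1$.

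\item Let $\psi_g$ be the translate to $g$ of a fixed smooth function with values in $[0,1]$, supported in $B_{\rho_0}$ and equal to $1$ on $B_{\rho_0/2}$. Put $d'=e^{-\xi M\psi_g}\cdot d$. Let $\G_g$ be the infimal $d'$-length of a path in $B_{2\rho_0}(g)$ joining the two terminals. A loop around $\A_{\rho_0/4,\rho_0/2}(g)$ meets both terminals, so we can choose $M$ such that $\G_g\le m_1/2$ for all $g$. Also $\G_g\ge e^{-\xi M}m_1$. Define $\wt d'$ and $\wt\G_g$ in the same way.

\item Put
\[
\tau=\frac{(C_*-1)e^{-\xi M}m_1}{100C_*},\qquad L=A+1+C_*e^{\xi M},\qquad\eta_2=\min\Big\{\frac\tau L,\frac{\rho_2}{10}\Big\}.
\]
Choose $\rho_3<\eta_2$ so that $\mathsf L(\eta_2,\rho_3)$ holds. Let $O_i$ be the set of points of $B_6$ at distance less than $\rho_3/3$ from $\Pi_i$.

\item By Lemma~\ref{lem-net}(b), we may require that a fixed compact subset of $O_i$ contains a connected network $N_i$ of bounded cost which passes within $\rho_3/3$ of every point of $\Pi_i$. Fix nonnegative $\chi_i\in C_c^\infty(O_i)$, so large on this compact set that $N_i$ has cost at most $\tau$ for $e^{-\xi\chi_i}\cdot d$. Let $\mathcal F$ consist of the functions $f=-M\psi_g-\chi_1-\chi_2$, one for each triple $(\alpha_1,\alpha_2,g)$.
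\end{enumerate}

The probability $\mathbb P[\wt\G_g\le\G_g]$ depends only on $r$. Let $\mathcal R$ be the set of $r$ for which it is at least $1/2$. For all other $r$, the reverse inequality has probability at least $1/2$, so by symmetry we only treat $r\in\mathcal R$. Let $E_r(z)$ be the event that conditions 1--7 hold and that some gate satisfies $\wt\G_g\le\G_g$. It is local in $U_r(z)$ by Axiom II. It has probability at least $1-q$ by Lemma~\ref{lem-dec}.

Assume $E_r(z)$ occurs. Fix such a gate and write $\G=\G_g$. Assertion (i) follows by rerouting along the loop in condition 2. We record two further facts.
\begin{enumerate}
\item[(F1)] A path of $d$-length at most $L$ and diameter greater than $2\eta_2$, with an endpoint in $\ol{O_i}$, meets a loop of $d$-length at most $\tau$ which meets both $\Pi_i$ and $N_i$. Indeed, the loop given by $\mathsf L(\eta_2,\rho_3)$ at that endpoint surrounds points of these two connected sets, and has smaller diameter than they do.
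\item[(F2)] Every path from $\Pi_1$ to $\Pi_2$ has $d'$-length at least $\G$. Indeed, if it is not contained in $B_{2\rho_0}(g)$, then it has a subpath in $\mathcal A\setminus B_{\rho_0}(g)$ of diameter at least $\rho_2$. This subpath has length at least $m_1>\G$.
\end{enumerate}

\step{Step 2: choosing $f$.} Let $\ell_1=d(K,\bdy B_6)$ and $\ell_2=d(K',\bdy B_6)$. Since a geodesic hits $B_1$,
\begin{equation}\label{gap}
d(K,K')\ge\ell_1+\ell_2+m_0 .
\end{equation}
Take paths $P_1$ from $K$ and $P_2$ from $K'$, stopped on hitting $\bdy B_6$, with lengths at most $\ell_i+\tau$. Call their final points $x_1,x_2$. By condition 2, the part of $P_i$ after it first hits the loop there has length at most $A+1$. By condition 3, $P_i$ therefore meets a loop around $B_{\rho_1}(x_i)$ of length at most $m_0/4$. Together with \eqref{gap} and $\tau\le m_0/4$, this gives
\begin{equation}\label{wrong}
d(K,B_{\rho_1}(x_2))\ge\ell_1+m_0/2,\qquad d(K',B_{\rho_1}(x_1))\ge\ell_2+m_0/2 .
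\end{equation}
In particular $|x_1-x_2|\ge\rho_1$. So we can choose disjoint arcs $\alpha_i\ni x_i$. Let $f\in\mathcal F$ correspond to $(\alpha_1,\alpha_2,g)$, and put $d_f=e^{\xi f}\cdot d$ and $\wt d_f=e^{\xi f}\cdot\wt d$. The support of $f$ avoids the unit circle, so $W_r(z)$ is unchanged by the shift. By Axiom III, $d_f$ and $\wt d_f$ are the rescaled metrics of $h+f_{z,r}$.

Take a path between the terminals of $d'$-length at most $\G+\tau$. Apply (F1) at both of its ends, and at the ends of the final parts of $P_1$ and $P_2$. Using the four loops and the networks $N_1,N_2$, we obtain
\begin{equation}\label{upper}
d_f(K,K')\le\ell_1+\ell_2+\G+9\tau .
\end{equation}

\step{Step 3: near-geodesics use the gate.} Let $P$ be a path from $K$ to $K'$ of $d_f$-length at most $d_f(K,K')+\tau$. By \eqref{upper}, this is less than $\ell_1+\ell_2+m_1$. So by \eqref{gap}, $P$ meets the set $Z=\ol{O_1}\cup\ol{O_2}\cup\ol{B_5}\subset\ol{B_6}$, which contains the support of $f$. Let $s$ and $t$ be its first and last times in $Z$. The parts of $P$ before $s$ and after $t$ have lengths at least $\ell_1$ and $\ell_2$.

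Suppose $P(s)\notin\ol{O_1}$. By the shape of $\Pi_2$, either $P(s)\in B_{\rho_1}(x_2)$ or $|P(s)|\le6-\rho_1/2$. By \eqref{wrong} in the first case and condition 4 in the second, the part before $s$ has length at least $\ell_1+m_1$. This is impossible. So $P(s)\in\ol{O_1}$, and likewise $P(t)\in\ol{O_2}$.

Hence $P|_{[s,t]}$ has a subpath from $\ol{O_1}$ to $\ol{O_2}$ which avoids $O_1\cup O_2$. Its $d_f$-length equals its $d'$-length and is at most $\G+10\tau<m_1$. So it stays in $B_7$ and has $d$-length at most $L$. Apply (F1) at both of its ends. Let $P'$ be a portion of it running from a point $u$ of the first loop to a point $v$ of the second. By (F2),
\[
\len(P';d_f)\ge\G-2\tau .
\]

Now take a path between the terminals of $\wt d'$-length at most $\wt\G_g+\tau\le\G+\tau$. By \eqref{opt}, its $d$-length is at most $L$, so (F1) applies at both of its ends. This path, four loops and the two networks join $u$ to $v$. Thus
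\[
\wt d_f(u,v)\le\G+\tau+6C_*\tau .
\]
Therefore $C_*\len(P';d_f)-\wt d_f(u,v)\ge(C_*-1)\G-9C_*\tau\ge\tau$. This proves (ii).
\end{proof}

\subsection{The first moment argument}

Apply Proposition~\ref{prop-force} with $q=p_0(\lambda,1/4)$. After interchanging the two metrics if necessary, there are infinitely many $k$ for which $J_k:=\{j\in(k,2k]:r_j\in\mathcal R\}$ has at least $k/2$ elements. We consider only these $k$.

Fix $R>0$, $L>0$ and disjoint closed discs $K,K'\subset B_R$. The inequality we are going to prove is unaffected by adding a constant to $h$. So we normalize by $h_{R+2}(0)=0$, which is preserved by all the shifts below. Put
\[
\Delta:=C_*D(K,K')-\wt D(K,K')\ge0,\qquad\Omega:=\{D(K,K')<D(K,\bdy B_R)\wedge L\}.
\]
On $\Omega$ there is a geodesic $P\subset B_R$ from $K$ to $K'$, by Arzel\`a--Ascoli and lower semicontinuity. Let $\mathcal Z_j$ be the set of $z\in\frac{r_j}{10}\mathbb Z^2\cap B_{R+1}$ such that $B_{8r_j}(z)$ misses $K\cup K'$. The constants $C_1,C_2,C_3$ below do not depend on $R,L,K,K'$.

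\step{Step 1: shortcuts add up.} Split $\mathcal Z_j$ into a bounded number of classes, within each of which the balls $B_{8r_j}(z)$ are disjoint. For one class, take a path from $K$ to $K'$ of nearly minimal length. It has disjoint subpaths as in the definition of $\mathsf S_{r_j}(z)$, one for each $z$ in the class for which this event occurs. Use \eqref{opt} on the rest of the path. This gives
\begin{equation}\label{addup}
\sum_{z\in\mathcal Z_j}W_{r_j}(z)\mathbf 1_{\mathsf S_{r_j}(z)}\le C_1\Delta .
\end{equation}

\step{Step 2: the Cameron--Martin density.} Let $Z_{f,z,j}$ be the Gaussian variable associated with the Cameron--Martin vector $f_{z,r_j}$. It need not be local, so we control it separately. By \eqref{adm}, the squared Cameron--Martin norm is at most a constant times the Dirichlet energy, which is scale invariant.

Fix $x$, a set $J'\subset J_k$ and functions $f^j\in\mathcal F$. The functions $f^j_{[x]_j,r_j}$ have disjoint supports. So each signed sum $\sum_{j\in J'}\pm Z_{f^j,[x]_j,j}$ has variance at most $C\#J'$. Take a union bound over $[x]_{2k}$, over $J'$ with $\#J'\ge\#J_k/4$, and over the functions and signs. We find a constant $T$, independent of $R$, such that with probability at least $1-C_R2^{-k}$, for each $x\in B_R$,
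\begin{equation}\label{dens}
\max_{f\in\mathcal F}|Z_{f,z,j}|\le T\quad\text{at }z=[x]_j
\end{equation}
for at least three quarters of the $j\in J_k$. By the Cameron--Martin formula, for every measurable $\Phi\ge0$,
\begin{equation}\label{cm}
\E\big[\Phi(h+f_{z,r_j})\mathbf 1_{|Z_{f,z,j}|\le T}\big]\le C_2\,\E[\Phi(h)] .
\end{equation}

\step{Step 3: most of the geodesic lies in usable balls.} For $z\in\mathcal Z_j$, let $\mathsf H_j(z)$ be the event that $\Omega$ and $E_{r_j}(z)$ occur, the bound in \eqref{dens} holds at $z$, and $P$ hits $B_{r_j}(z)$. Combine Lemma~\ref{lem-cover}, Step 2 and the Borel--Cantelli lemma. A.s.\ on $\Omega$, for each $t\in(0,D(K,K'))$ and all large $k$, the event $\mathsf H_j([P(t)]_j)$ occurs for at least half of the $j\in J_k$. Integrate over $t$, and use Fatou's lemma and Proposition~\ref{prop-force}(i). We obtain
\begin{equation}\label{most}
\tfrac12D(K,K')\mathbf 1_\Omega\le\liminf_{k\to\infty}\frac A{\#J_k}\sum_{j\in J_k}\sum_{z\in\mathcal Z_j}W_{r_j}(z)\mathbf 1_{\mathsf H_j(z)} .
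\end{equation}

\step{Step 4: testing against cylinder functions.} Let $\Psi\ge0$ be a bounded Lipschitz function of finitely many variables $(h,\varphi_i)$, with $\varphi_i\in C_c^\infty$. Then $|\Psi(h+f_{z,r})-\Psi(h)|\le C_\Psi r^2$. Adding $f_{z,r}$ leaves $W_r(z)$ unchanged and does not increase $D(K,K')$. So Proposition~\ref{prop-force}(ii) and \eqref{cm} give
\[
\E\big[\Psi W_{r_j}(z)\mathbf 1_{\mathsf H_j(z)}\big]\le C_2\,\#\mathcal F\;\E\big[(\Psi+C_\Psi r_j^2)W_{r_j}(z)\mathbf 1_{\mathsf S_{r_j}(z)}\mathbf 1_{D(K,K')\le L}\big].
\]
Sum over $z$ using \eqref{addup}, average over $j\in J_k$, and let $k\to\infty$. By \eqref{most} and Fatou's lemma,
\[
\E\big[\Psi\,D(K,K')\mathbf 1_\Omega\big]\le C_3\,\E\big[\Psi\,\Delta\,\mathbf 1_{D(K,K')\le L}\big].
\]
Both $D(K,K')\mathbf 1_\Omega$ and $\Delta\mathbf 1_{D(K,K')\le L}$ are bounded measurable functions of $h$, and $\Psi$ is arbitrary. So $D(K,K')\le C_3\Delta$ a.s.\ on $\Omega$.

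Let $L\to\infty$. A.s., for all $R\in\mathbb N$ and all disjoint rational discs $K,K'\subset B_R$ with $D(K,K')<D(K,\bdy B_R)$,
\[
\wt D(K,K')\le(C_*-C_3^{-1})D(K,K').
\]
Any path of finite $D$-length lies in some $B_{R-2}$. Cut it into pieces of length less than $D(\ol{B_{R-1}},\bdy B_R)$, and shrink discs onto the endpoints of each piece. Lower semicontinuity of $\wt D$ and Axiom I give $\wt D\le(C_*-C_3^{-1})D$. This contradicts the minimality of $C_*$. Hence $C_*=1$, which proves the uniqueness assertion of Theorem~\ref{thm-unique}. \qed

\section{Proofs of the main theorems}\label{sec-end}

\subsection{Convergence of the metrics}

Let $D$ be a subsequential limit from Proposition~\ref{prop-sub}. Let $Z(h)\in(0,\infty)$ be the $D$-distance between the left and right sides of the unit square. Then $1$ is a median of $Z$.

We claim that it is the only median. Otherwise there are medians $m<m'$, so that $\mathbb P[Z\le m]=1/2$ and $\mathbb P[m<Z<m']=0$. Let $f\in C_c^\infty$ and $f^0=f-f_1(0)$. By Axiom III, a.s.\ the values $Z(h+tf^0)$ for rational $t$ are given by a continuous function of $t$. By absolute continuity, they avoid $(m,m')$. So the event $\{Z\le m\}$ is a.s.\ invariant under the shift by $f^0$. These shifts are dense in the Cameron--Martin space, so the event has probability $0$ or $1$ \cite[Section 2.5]{Bog}. This is a contradiction.

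By Section~\ref{sec-unique}, any two subsequential limits are proportional, even for different mollifiers. By the claim they are equal. This completes the proof of Theorem~\ref{thm-unique}, and proves Theorem~\ref{thm-conv} except for the statement about fixed points.

\subsection{Fixed points and the subcritical phase}

Fix $R$ and a small $\zeta$, and take $\nu$ as in Lemma~\ref{lem-coarse}. Constants multiplying $\zeta$ in exponents do not depend on $\zeta$. By Proposition~\ref{prop-scales}, we may decrease $p$, and we have $c\delta^{C\zeta}H_\delta\le\ol H\le CH_\delta$. For large $k$ and small $\ep$, work on the event that Lemmas~\ref{lem-osc} and~\ref{lem-coarse} hold at every scale $\delta=r_l$ with $l\ge k$ and $\delta\ge\ep^{1-2\nu}$. Its probability is at least $1-C2^{-k}$.

For $x\in B_R$, cover $\ol{B_{1000\delta}(x)}$ by $O(\delta^{-2\nu})$ balls of radius $\delta'$. By Lemma~\ref{lem-net}(b), the loops of Lemma~\ref{lem-coarse}(a) give a connected network $N_l(x)$ of cost at most $\delta^{-C\zeta}H_\delta e^{\xi h_\delta(x)}$. It meets every continuum of diameter greater than $10\delta$ which intersects $\ol{B_{1000\delta}(x)}$. In particular it meets $N_{l+1}(x)$. At the last scale $\delta$, it meets a segment from $x$ of Euclidean length $11\delta$. The $D_h^\ep$-length of this segment obeys the same bound, by Lemma~\ref{lem-osc} and $H_\delta\ge c\ep$.

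So $x$ and $N_k(x)$ lie in a connected network whose cost, divided by $\fa_\ep$, is at most
\[
\Sigma_k(x):=\sum_{l\ge k,\ r_l\ge\ep^{1-2\nu}}r_l^{-C\zeta}\,\frac{H_{r_l}}{\fa_\ep}\,e^{\xi h_{r_l}(x)} .
\]
It follows that for $z,w\in B_R$,
\begin{align}
\fa_\ep^{-1}D_h^\ep(z,w)&\le\Sigma_k(z)+\Sigma_k(w)&&\text{if }|z-w|\le r_k,\label{near}\\
\fa_\ep^{-1}D_h^\ep(z,w)&\le\fa_\ep^{-1}D^\ep_h\big(\ol{B_{r_k}(z)},\ol{B_{r_k}(w)}\big)+\Sigma_k(z)+\Sigma_k(w)&&\text{if }|z-w|>20r_k.\label{far}
\end{align}

\begin{proof}[End of the proof of Theorem~\ref{thm-conv}]
We have $H_r/\fa_\ep\le Cr^\beta$. For fixed $x$, a.s.\ $h_{r_l}(x)=o(l)$. So for small $\zeta$, a.s.\ $\Sigma_k(x)\to0$ as $k\to\infty$, uniformly in $\ep$. The distance between the two discs in \eqref{far} converges in probability to their $D_h$-distance. This is finite, and it increases to $D_h(z,w)$ as $k\to\infty$. Thus \eqref{far} shows that $D_h(z,w)<\infty$ a.s.\ and that $\fa_\ep^{-1}D^\ep_h(z,w)\to D_h(z,w)$ in probability.
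\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm-sub}]
We showed that $Q>0$ after Proposition~\ref{prop-scales}. By a union bound and Lemma~\ref{lem-osc}, for each $t>0$,
\begin{equation}\label{max}
\sup_{B_R}|h_\delta|\vee\sup_{B_R}|h^*_\delta|\le(2\sigma+t)\log\delta^{-1}
\end{equation}
outside an event of probability polynomially small in $\delta$. So $\fa_\ep\ge\ep^{2\sigma\xi+o(1)}$, that is, $Q\ge\xi^{-1}-2\sigma$.

We next compare $H_\delta$ with $\fa_\delta$, for small $\delta=r_l\ge\ep^{1-2\nu}$. Take a shortest $D^\ep_h$-crossing of $\A_{1,2}(0)$, starting at $x_0\in\bdy B_1$. Let $x_{i+1}$ be the point where it next exits $B_{5\delta}(x_i)$. The polygon through these points crosses $\A_{1,3/2}(0)$. By Lemmas~\ref{lem-osc} and~\ref{lem-coarse}(b), its $D_h^\delta$-length is at most
\[
\sum_i5\delta^{1-\zeta}e^{\xi h_\delta(x_i)}\le\delta^{1-C\zeta}H_\delta^{-1}X_1(0).
\]
By Proposition~\ref{prop-scales}, with probability close to $1$ this length is at least $c\fa_\delta$ and $X_1(0)\le C\fa_\ep$. Hence
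\[
H_\delta/\fa_\ep\le C\delta^{1-C\zeta}/\fa_\delta\le\delta^{\xi Q-C\zeta-o(1)} .
\]

Suppose $Q>2\sigma$, and take $\zeta$ and $t$ small. The last bound and \eqref{max} show that $\sup_{B_R}\Sigma_k\to0$ in probability as $k\to\infty$, uniformly in $\ep$. By \eqref{near}, the metrics $\fa_\ep^{-1}D^\ep_h$ are asymptotically equicontinuous in probability. The same is true for $h+f$ when $f$ is bounded. Combined with lsc convergence, this gives local uniform convergence to a continuous limit. Finally, a continuous length metric $D$ has $D(z,\bdy B_r(z))>0$ for all $z$ and $r$, so it induces the Euclidean topology.
\end{proof}

\section{Open problems}\label{sec-open}

We have treated only the planar, translation invariant part of \cite[Problem 7.19]{GM}. The following questions are not answered here.

\begin{prob}[Higher dimensions]
Do Theorems~\ref{thm-conv} and~\ref{thm-unique} have analogs, for all $\xi>0$, for fields on $\mathbb R^d$ with spectral density comparable to $|\omega|^{-d}$? The variance bound in Lemma~\ref{lem-var} uses planarity only through hole filling. However, we glue paths with loops throughout.
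\end{prob}

\begin{prob}[Pointwise covariance bounds]
Can \eqref{adm} be replaced by the assumption that $h$ is stationary with covariance $\log|x-y|^{-1}+O(1)$? The Cameron--Martin space may then contain no nonzero compactly supported function.
\end{prob}

\begin{prob}[Dependence on the field]
For self-similar admissible fields, how does $Q$ depend on the angular profile $a$? Does $D_h$ induce the Euclidean topology when $Q=2\sigma$?
\end{prob}

\begin{thebibliography}{99}\small
\bibitem{BJJ} T. Banakh, E. Jab\l o\'nska and W. Jab\l o\'nski. The continuity of additive and convex functions which are upper bounded on non-flat continua in $\mathbb R^n$. \emph{Topol. Methods Nonlinear Anal.} 54, 2019.
\bibitem{BKS} I. Benjamini, G. Kalai and O. Schramm. First passage percolation has sublinear distance variance. \emph{Ann. Probab.} 31, 2003.
\bibitem{vdBK} J. van den Berg and H. Kesten. Inequalities for the time constant in first-passage percolation. \emph{Ann. Appl. Probab.} 3, 1993.
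\bibitem{Bog} V. I. Bogachev. \emph{Gaussian Measures}. Amer. Math. Soc., 1998.
\bibitem{Cha} S. Chatterjee. \emph{Superconcentration and Related Topics}. Springer, 2014.
\bibitem{CDP} W.-K. Chen, N. Dafnis and G. Paouris. Improved H\"older and reverse H\"older inequalities for Gaussian random vectors. \emph{Adv. Math.} 280, 2015.
\bibitem{CZ} A. Contreras Hip and Z. Zhuang. Weak exponential metrics for high-dimensional log-correlated Gaussian fields. arXiv:2512.06292.
\bibitem{DMN} G. Da Prato, P. Malliavin and D. Nualart. Compact families of Wiener functionals. \emph{C. R. Acad. Sci. Paris} 315, 1992.
\bibitem{Dev} C. Devlin VI. Almost sure convergence of Liouville first passage percolation. arXiv preprint, 2023.
\bibitem{DDDF} J. Ding, J. Dub\'edat, A. Dunlap and H. Falconet. Tightness of Liouville first passage percolation for $\gamma\in(0,2)$. \emph{Publ. Math. IH\'ES} 132, 2020.
\bibitem{DGdim} J. Ding and E. Gwynne. The fractal dimension of Liouville quantum gravity: universality, monotonicity, and bounds. \emph{Comm. Math. Phys.} 374, 2020.
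\bibitem{DGtight} J. Ding and E. Gwynne. Tightness of supercritical Liouville first passage percolation. \emph{J. Eur. Math. Soc.} 25, 2023.
\bibitem{DGunique} J. Ding and E. Gwynne. Uniqueness of the critical and supercritical Liouville quantum gravity metrics. \emph{Proc. Lond. Math. Soc.} 126, 2023.
\bibitem{DGconst} J. Ding and E. Gwynne. Up-to-constants comparison of Liouville first passage percolation and Liouville quantum gravity. arXiv:2108.12060.
\bibitem{DGconf} J. Ding and E. Gwynne. Regularity and confluence of geodesics for the supercritical Liouville quantum gravity metric. \emph{Probab. Math. Phys.} 5, 2024.
\bibitem{DGS} J. Ding, E. Gwynne and A. Sep\'ulveda. The distance exponent for Liouville first passage percolation is positive. \emph{Probab. Theory Related Fields} 181, 2021.
\bibitem{DGZ} J. Ding, E. Gwynne and Z. Zhuang. Tightness of exponential metrics for log-correlated Gaussian fields in arbitrary dimension. arXiv:2310.03996.
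\bibitem{DZ} J. Ding and F. Zhang. Non-universality for first passage percolation on the exponential of log-correlated Gaussian fields. arXiv:1506.03293.
\bibitem{DFGPS} J. Dub\'edat, H. Falconet, E. Gwynne, J. Pfeffer and X. Sun. Weak LQG metrics and Liouville first passage percolation. \emph{Probab. Theory Related Fields} 178, 2020.
\bibitem{GMlocal} E. Gwynne and J. Miller. Local metrics of the Gaussian free field. \emph{Ann. Inst. Fourier} 70, 2020.
\bibitem{GM} E. Gwynne and J. Miller. Existence and uniqueness of the Liouville quantum gravity metric for $\gamma\in(0,2)$. \emph{Invent. Math.} 223, 2021.
\bibitem{Kah} J.-P. Kahane. Sur le chaos multiplicatif. \emph{Ann. Sci. Math. Qu\'ebec} 9, 1985.
\bibitem{Kur} K. Kuratowski. \emph{Topology, Vol. II}. Academic Press, 1968.
\bibitem{MRV} S. Muirhead, A. Rivera and H. Vanneuville, with an appendix by L. K\"ohler-Schindler. The phase transition for planar Gaussian percolation models without FKG. arXiv:2010.11770.
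\bibitem{Pf} J. Pfeffer. Weak Liouville quantum gravity metrics with matter central charge $\mathbf c\in(-\infty,25)$. \emph{Probab. Math. Phys.} 5, 2024.
\bibitem{Sha} A. Shamov. On Gaussian multiplicative chaos. \emph{J. Funct. Anal.} 270, 2016.
\end{thebibliography}

\end{document}
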